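# Partial regularity of the free boundary in the two-phase Stefan problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every weak solution of the two-phase Stefan problem without an initial mushy region, in any dimension, has a $C^\infty$ free boundary outside a closed singular set. The singular set is nowhere dense in the free boundary, carries no heat flux, and projects to a Lebesgue null set in space. No flatness, nondegeneracy or monotonicity is assumed, and no regularity of the initial interface. The size estimate is sharp: any closed null set can consist of singular points for all time.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$ be open, $Q=\Omega\times(0,T)$ and $c_\pm>0$. A *weak solution* of the two-phase Stefan problem is a temperature $u\in C(Q)$ and a measurable liquid fraction $\chi:Q\to[0,1]$ such that
$$
\partial_t h=\Delta u\ \text{ in }\mathcal D'(Q),\qquad h=c_+u^+-c_-u^-+\chi, \tag{1.1}
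$$
with $\chi=1$ a.e. in $\{u>0\}$ and $\chi=0$ a.e. in $\{u<0\}$. Continuity is no restriction, by Caffarelli–Evans [CE] and DiBenedetto [DiB]. We say that there is *no initial mushy region* if

**(H)** for a.e. $x$ there are arbitrarily small $t>0$ with $u(x,t)\ne0$.

This holds when $u$ is continuous up to $t=0$ and $|\{u(\cdot,0)=0\}|=0$. That is the setting in which Kim and Požár [KP] proved that weak and viscosity solutions coincide.

Let $\Gamma=\{u=0\}$. A point of $\Gamma$ is *regular* if, near it and after a spatial rotation:

- $\Gamma$ is a $C^\infty$ graph $x_n=F(x',t)$ separating $\{u>0\}$ from $\{u<0\}$;
- $u$ is $C^\infty$ up to $\Gamma$ from each side, and both one-sided spatial gradients are nonzero.

At such points the Stefan condition $V=|\nabla u^+|-|\nabla u^-|$ holds classically. The other points of $\Gamma$ form the relatively closed *singular set* $\Sigma$. The heat fluxes at the free boundary are the nonnegative Radon measures
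$$
\mu^\pm=(\Delta-c_\pm\partial_t)u^\pm,\qquad \mu=\mu^++\mu^- .
$$
They are supported in $\Gamma$, and $\partial_t\chi=\mu^+-\mu^-$.

### Previous results

The one-phase problem is monotone in time and reduces to an obstacle problem. Its free boundary is well understood, from Caffarelli [C1] to Figalli–Ros-Oton–Serra [FRS].

With two phases this reduction fails, and the regularity theory has been conditional. Athanasopoulos, Caffarelli and Salsa proved that Lipschitz free boundaries are $C^1$ under a nondegeneracy condition, and that corners can persist without it [ACS1]. They also treated suitably flat free boundaries [ACS2]. Koch [K] improved $C^1$ to $C^\infty$. Choi and Kim [CK] proved regularization near a class of Lipschitz initial data.

More recently, Ferrari, Giovagnoli and Jesus [FGJ] studied the linearized problem for flat solutions whose two fluxes are comparable. Kriventsov and Weiss [KW] classified radial singularities, and they note the lack of monotonicity and frequency formulas for this problem. For general weak solutions, Paiano and Velichkov [PV] proved $L^1$ continuity in time of the phases and bounds on their displacement. To our knowledge, for $n\ge2$ it was not known that a general weak solution has any regular point.

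### Results

**Theorem 1.** *Let $u$ be a weak solution satisfying* (H).

(a) *The singular set carries no heat flux: $\mu(\Sigma)=0$.*

(b) *The regular points are open and dense in $\Gamma$.*

(c) *For $0<t_1<t_2<T$ there is a relatively closed set $N\subset\Omega$ with $|N|=0$ such that $\Sigma$ does not meet $(\Omega\setminus N)\times[t_1,t_2]$.*

Thus $\mu^\pm=|\nabla u^\pm|\,d\mathcal H^{n-1}dt$ on a smooth hypersurface, and all melting and freezing is accounted for by the classical Stefan condition. The nondegeneracy assumed in [ACS1] holds automatically at $\mu$-almost every point, in both phases.

Without (H), our proof shows that $\Sigma\setminus\{(x,t):u(x,\cdot)\equiv0\text{ on }(0,t]\}$ is $\mu$-null and has null spatial projection.

In this generality (c) cannot be improved to a dimension bound.

**Proposition 2.** *For every closed null set $N\subset\mathbb R^n$ there is a weak solution in $\mathbb R^n\times(0,\infty)$ satisfying* (H) *with $N\times(0,\infty)\subset\Sigma$.*

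We do not address whether smooth initial data give a smaller singular set. The main local estimate is the following. It has no nondegeneracy hypothesis and no restriction on the length of the time interval.

**Theorem 3.** *There are $\bar\varepsilon,C>0$, depending only on $n$ and $c_\pm$, with the following property. Let $I$ be a compact interval and $u$ a weak solution near $\overline B_4\times I$ with $|u|\le\varepsilon\le\bar\varepsilon$. Suppose that for each $t\in I$ there is $f(t)\in[-1,1]$ such that, in $B_4$,*
$$
u(\cdot,t)>0\ \text{ for }x_n>f(t)+\varepsilon,\qquad u(\cdot,t)<0\ \text{ for }x_n<f(t)-\varepsilon .
$$
*Then*
$$
\mu\big(\Sigma\cap(B_1\times I)\big)\le C\varepsilon^{1/4}\big(1+\mu(B_4\times I)\big).
$$

### Method

We prove Theorem 3 by an improvement of flatness in which time is measured by the total heat flux. Either phase may degenerate, and the front may reverse direction arbitrarily often. The general scheme is that of De Silva [D] and De Silva–Forcillo–Savin [DFS]. The limiting equation also appears in Chang-Lara–Guillen [CG].

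We then show that flat configurations occur in every set of positive flux. Where the front moves, the time integral of $u^+$ solves the obstacle problem after blow-up at almost every point, although it need not do so before. Where the front does not move, the two fluxes cancel and the blow-up is harmonic, as in two-phase problems for harmonic measure [KPT]. Both blow-ups give flatness only in measure. A maximum principle in two time variables (Lemma 2.3) removes the remaining small inclusions of the wrong phase.

### Quoted results

Besides standard linear elliptic and parabolic theory (see [L]), we use three results.

**(C) Comparison** ([F], [M]; see also [KP, §4]). Let $(\bar u,\bar\chi)$ be as in (1.1), but with $\partial_t\bar h\ge\Delta\bar u$, in a cylinder. If $h\le\bar h$ initially and $u\le\bar u$ on the lateral boundary, then $h\le\bar h$. The same holds for bounded solutions in the whole space.

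**(O) Global obstacle solutions** ([C1], [C2]). Suppose that $w\ge0$ solves $\Delta w=a\mathbf 1_{\{w>0\}}$ in $\mathbb R^n$, with $a>0$ and $|\{w=0\}|>0$. Then $\{w=0\}$ is convex with $C^1$ boundary.

**(R) Higher regularity** ([ACS1], [K]). Suppose that, near a point, $\Gamma$ is a space-time Lipschitz graph $x_n=F(x',t)$ separating the two phases, and that $|u|\ge c|x_n-F|$ with $c>0$. Then the point is regular.

### Conventions

We assume $n\ge2$, adding a dummy variable if necessary. Replacing $u$ by $Ku(x,Kt)$, we assume $c_\pm\le1$. *Universal* constants depend only on $n$ and $c_\pm$.

The map $(u,\chi)\mapsto(-u,1-\chi)$ exchanges the phases. *Rescaling by $r$* means passing to $u(rx,r^2t)$ and $\chi(rx,r^2t)$. This preserves (1.1) and multiplies the $\mu$-measure of corresponding sets by $r^{-n}$. We write $Q_r=B_r\times(-r^2,0]$. The word "caloric" refers to the operator $\Delta-c_\pm\partial_t$ of the phase in question.

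## 2. Time integrals of the temperature

The functions $u^\pm$ are continuous, nonnegative, and caloric where positive. They are therefore subcaloric, which is why $\mu^\pm\ge0$. In an open set where $\chi=1$ a.e., $u$ is nonnegative and caloric. The analogous statement holds where $\chi=0$.

We use the representative of $\chi$ that is weakly-$*$ continuous in time. Since $u$ is continuous, $\mu$ gives no mass to time slices. For $J=[s,t]$ put
$$
w_J^\pm(x)=\int_Ju^\pm(x,t')\,dt',\qquad \pi^\pm_J(A)=\mu^\pm(A\times J).
$$
Integration in time gives
$$
\Delta(w_J^+-w_J^-)=h(t)-h(s),\qquad \pi_J^+-\pi_J^-=\chi(t)-\chi(s),\tag{2.1}
$$
$$
\Delta w_J^\pm=\pi_J^\pm+c_\pm\big(u^\pm(t)-u^\pm(s)\big).\tag{2.2}
$$

Since $\partial_t\chi$ is a measure, $\chi(x,\cdot)$ is locally of bounded variation for a.e. $x$, and $|\partial_t\chi|=dx\otimes|\partial_t\chi(x,\cdot)|$. Hence $|\partial_t\chi|$ vanishes on sets with null spatial projection, and
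$$
\int_A\#\{\text{sign changes of }u(x,\cdot)\text{ in }J\}\,dx\le|\partial_t\chi|(A\times J).\tag{2.3}
$$

**Lemma 2.1.** *Let $R'<R$ and $m>0$. Suppose that $w\ge0$ is continuous in $\overline B_R$, that $\Delta w\ge-1$, and that $|\{w=0\}\cap B_{R'}|\ge m$. Then*
$$
\sup_{B_{R'}}w\le C(n,R,R',m)\big(1+|\Delta w|(B_R)\big).
$$

*Proof.* Write $w=H-G(\Delta w)$, where $G$ is the positive Green operator of $B_R$ and $H\ge0$ is harmonic. On $\{w=0\}$ we have $H\le G|\Delta w|$, and $\|G|\Delta w|\|_{L^1}\le C|\Delta w|(B_R)$. This bounds $\inf_{B_{R'}}H$. Conclude by Harnack's inequality and $w\le H+G1$. ∎

The next lemma is Caffarelli's nondegeneracy argument. It survives the loss of monotonicity in time.

**Lemma 2.2.** *Let $J=[t_1,t_2]$. If $u(\cdot,t_1)<0$ and $w_J^+<r^2/2n$ in $B_{2r}$, then $u<0$ in $B_r\times J$.*

*Proof.* If $w_J^+(x)>0$, then $u(x,t)>0$ for some $t\in J$. Near $x$ we then have $\Delta w_J^+\ge\pi^+_{[t_1,t]}\ge\chi(t)-\chi(t_1)=1$.

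Suppose that $w^+_J(y)>0$ with $y\in B_r$. Then $w_J^+-|x-y|^2/2n$ is subharmonic in $\{w_J^+>0\}\cap B_r(y)$, positive at $y$, and nonpositive on the boundary. This is impossible.

So $u^+=0$ and $\mu^+=0$ in $B_r\times J$. There $\chi$ is nonincreasing in time, hence zero. The strong maximum principle gives $u<0$. ∎

**Lemma 2.3 (clearing).** *Let $D\subset\mathbb R^n$ be open. Let $J_k=J_k^1\cup J_k^2$, where $J_k^1,J_k^2$ are consecutive compact intervals. Let $u_k$ be solutions near $D\times J_k$ with $\sup_{D\times J_k}|u_k|\to0$. Suppose that, in $L^1_{\rm loc}(D)$,*
$$
\int_{J_k}u_k^+\,dt\ \text{ is bounded},\qquad\int_{J_k}u_k^-\,dt\to0,\qquad\int_{J_k^1}u_k\,dt\to W,
$$
*where $W$ is continuous and positive. Then for each compact $K\subset D$ we have $u_k>0$ on $K\times J_k^2$ for large $k$.*

*Proof.* Drop the index $k$. Let $t_0=\min J$ and $w(x,t)=\int_{t_0}^tu$. Let $K'\subset D$ be a closed $r$-neighborhood of $K$, and put $2\sigma=\min_KW$.

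By (2.2) and the mean value inequality, $|w|\le M$ on $K'\times J$ and $\delta:=\sup_{K'}w_J^-\to0$. By (2.1), $\Delta w$ is bounded, and hence so is $\nabla w$ on $K'\times J$. These bounds are independent of $k$. For large $k$, we also have $w>\sigma$ on $K$ at the final time of $J^1$.

Fix $x_0\in K$ and set
$$
\zeta(x,s)=\sigma-w(x,s)+Mr^{-2}|x-x_0|^2 .
$$
Choose $c>0$, independent of $k$ and $x_0$, so that $c\,\Delta(\zeta^+)^2\le\frac12$ in $B_r(x_0)$ for every $s$. We claim that, once $\delta<c\sigma^2$,
$$
\Phi(x,s,t):=w(x,s)-w(x,t)-c\,\zeta^+(x,s)^2\le0\qquad\text{for }x\in\overline B_r(x_0),\ s\le t\text{ in }J.
$$

Otherwise, for small $\eta>0$, the function $\Phi-\eta(s+t)$ has its maximum at a point where $\Phi>0$. At that point $s<t$. Also $w(x,s)-w(x,t)\le\delta$, while $\zeta\ge\sigma$ if $s=t_0$ or $|x-x_0|=r$. So $s>t_0$ and $x$ is interior. Varying $s$, and decreasing $t$, gives
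$$
u(x,s)(1+2c\zeta^+)=\eta,\qquad u(x,t)\le-\eta .
$$
Thus a neighborhood of $x$ is liquid at time $s$ and solid at time $t$. In that neighborhood (2.1) gives $\Delta_x\Phi\ge h(s)-h(t)-\frac12\ge\frac12$. This contradicts maximality and proves the claim.

Taking $x=x_0$, we see that $w(x_0,\cdot)$ is nondecreasing once it reaches $\sigma$. So in $O=\{x\in\operatorname{int}K,\ w>\sigma\}$ we have $u\ge0$, and $\chi$ is nondecreasing in time. Moreover $O\supset\operatorname{int}K\times J^2$.

Given $(x,t)\in O$, there is $s<t$ with $(x,s)\in O$ and $u(x,s)>0$. Then $\chi=1$ in a thin cylinder around $\{x\}\times[s,t]$, and $u(x,t)>0$ by the strong maximum principle. Apply this with a slightly larger $K$. ∎

**Lemma 2.4.** *For a.e. $x$ the following holds. If $u(x,s)\neq0$, then the zeros of $u(x,\cdot)$ in $[s,T)$ are isolated, and $u(x,\cdot)$ changes sign at each of them.*

*Proof.* For $J=[t_1,t_2]$ with rational endpoints, let
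$$
Z=\{x:u(x,t_1)<0,\ u(x,\cdot)\le0\text{ on }J\}.
$$
Let $x_0\in Z$ be a density point. Near $x_0$ the function $w_J^+$ is subharmonic, and it vanishes on $Z$. So
$$
\sup_{B_r(x_0)}w_J^+\le Cr^{-n}|B_{2r}(x_0)\setminus Z|\sup_{B_{2r}(x_0)}w_J^+ .
$$
Iterating gives $\sup_{B_r(x_0)}w_J^+=o(r^2)$. By Lemma 2.2, $u(x_0,\cdot)<0$ on $J$.

Consequently, for a.e. $x$, if $u(x,\cdot)\le0$ on an open interval and is negative at some time in it, then it is negative at all later times in it. The same holds with the signs reversed. By (2.3), for a.e. $x$ there are locally finitely many sign changes. These facts give the lemma. ∎

## 3. Improvement of flatness

We start with a linear estimate.

**Lemma 3.1.** *Let $0<\sigma\le r\le s/10$ and $a\ge0$. Let $\phi\ge0$ be continuous and subcaloric in $Q_s$, zero for $x_n\le-\sigma$, and caloric for $x_n>\sigma$. Suppose that $|\phi-ax_n^+|\le E$. Then there is $a'\ge0$ with $|a'-a|\le CE/s$ and*
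$$
|\phi-a'x_n^+|\le C\big(Er^2/s^2+\sigma(a+E/s)\big)\quad\text{in }Q_r .
$$

*Proof.* Take $s=1$. The function $\phi-a(x_n+\sigma)$ is subcaloric in $\{x_n>-\sigma\}$, at most $E$, and zero on the flat boundary. So it is at most $CE(x_n+\sigma)$ in $Q_{3/4}$. Hence $\phi\le C\sigma(a+E)$ where $|x_n|\le\sigma$.

Let $H$ be caloric in $Q_{3/4}\cap\{x_n>\sigma\}$, with zero data on the flat boundary and data $\phi-ax_n$ on the rest of the parabolic boundary. Then $|\phi-ax_n-H|\le C\sigma(a+E)$. Boundary estimates give $H=a_1(x_n-\sigma)+O(Er^2)$ in $Q_r$, with $|a_1|\le CE$. Since $\phi\ge0$, we may take $a'=(a+a_1)^+$. ∎

We say that *the interface lies between $a$ and $b$* in a region if, at each time, $\chi=0$ a.e. for $x_n<a$ and $\chi=1$ a.e. for $x_n>b$. An *interface point* at time $t$ is a point having no neighborhood in which $\chi(\cdot,t)$ is a.e. $0$ or a.e. $1$.

A *clock* is a positive Lipschitz function $\omega$ on a compact interval $I\ni0$ such that $|\omega'|\le\omega$ and
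$$
\tau(t)=\int_0^t\omega
$$
maps $I$ onto $[-1,1]$. On rescaling by $\rho<1$, the clock becomes $\rho\,\omega(\rho^2t)$, restricted to the times that correspond to $|\tau|\le\rho$. Slopes are rescaled in the same way.

**Definition.** Let $\omega$ be a clock and $\psi\ge0$ a continuous function on $I$. A solution in $B_{10}\times I$ is *$(\varepsilon,\psi)$-planar* in the unit direction $e$ if $\omega\le\varepsilon^2$ and the following holds. For each $t\in I$ there are $f\in[-4,4]$ and $\alpha,\beta\ge0$ such that, with $z=x\cdot e-f$:

- (P1) $\chi(\cdot,t)=1$ a.e. for $z>\varepsilon$, and $\chi(\cdot,t)=0$ a.e. for $z<-\varepsilon$;
- (P2) $|u-\alpha z^++\beta z^-|\le\varepsilon\omega$;
- (P3) $|\alpha+\beta-\omega|\le\psi\omega$.

**Proposition 3.2.** *There are universal $\rho,\varepsilon_0,C_0>0$ with the following property. Let $u$ be $(\varepsilon,\psi)$-planar in the direction $e$, with*
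$$
\varepsilon\le\varepsilon_0,\qquad\psi\le2,\qquad\int_I\psi\,d\tau\le\varepsilon_0 .
$$
*Suppose that the origin is an interface point at time $0$. Then the rescaling of $u$ by $\rho$ is $\big(\varepsilon/2,\ \psi(\rho^2\cdot)+C_0\varepsilon\big)$-planar in a direction $e'$ with $|e'-e|\le C_0\varepsilon$.*

*Proof.* Consider a sequence of such solutions with $e=e_n$, $\varepsilon\to0$ and $\int\psi\,d\tau\to0$. It suffices to prove the conclusion along a subsequence, with universal $\rho$ and $C_0$. We omit the index; "eventually" and $o(1)$ refer to this sequence.

On a time interval of bounded length, $\omega$ varies by a bounded factor and $\tau$ varies by $O(\varepsilon^2)$. We use this repeatedly.

**Step 1. A moving frame.** Let $\varphi\in C_c^\infty(B_1(7e_n))$ have integral one. Replace $\alpha$ by $\int\varphi\,\partial_nu\,dx+C\varepsilon\omega$. By (P2), this changes $\alpha$ by $O(\varepsilon\omega)$ and keeps it nonnegative. Define $\beta$ in the same way near $-7e_n$. Since $u$ is caloric in these two balls, integration by parts and (P2) give
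$$
|\alpha'|+|\beta'|\le C\varepsilon\omega,\qquad\alpha+\beta\le(3+C\varepsilon)\omega.\tag{3.1}
$$

Test (1.1) with $\varphi_1(x')\varphi_2(x_n)\in C_c^\infty(B_{10})$, where $\int\varphi_1=1$ and $\varphi_2=1$ on $[-5,5]$. By (P1), (P2) and $|f(0)|\le\varepsilon$,
$$
f(t)=-\int_0^t(\alpha-\beta)+O(\varepsilon).\tag{3.2}
$$
Put $v=\alpha-\beta$ and replace $f$ by $-\int_0^tv$.

Until Step 5 we use the coordinates $x-f(t)e_n$. In these coordinates the equation is
$$
D_th=\Delta u,\qquad D_t=\partial_t+v\partial_n .
$$
Put $L_\pm=\Delta-c_\pm D_t$ and $P=\alpha x_n^+-\beta x_n^-$. In $B_5\times I$ the interface lies between $\pm C\varepsilon$, and $|u-P|\le C\varepsilon\omega$.

**Step 2. Trapping.** For $|x_0'|\le2$, $|\tau_0|\le\frac12$ and fixed $R\le\frac14$, let
$$
\mathcal B_R=B_R((x_0',0))\times\{|\tau-\tau_0|<R\}.
$$
Suppose that the interface lies between $a$ and $b$ in $\mathcal B_R$, where $|a|,|b|\le C\varepsilon$. Then eventually, in $\mathcal B_{R/2}$,
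$$
\begin{aligned}
(\alpha-C_R\varepsilon\omega)(x_n-b)^+&\le u^+\le(\alpha+C_R\varepsilon\omega)(x_n-a)^+,\\
(\beta-C_R\varepsilon\omega)(x_n-a)^-&\le u^-\le(\beta+C_R\varepsilon\omega)(x_n-b)^-.
\end{aligned}\tag{3.3}
$$

Indeed, $L_+[\alpha(x_n-a)]=O(\varepsilon\omega)$ by (3.1) and $\omega\le\varepsilon^2$. So in $\{x_n>a\}$ the function $\phi=u^+-\alpha(x_n-a)$ satisfies $L_+\phi\ge-C\varepsilon\omega$ and $\phi\le C\varepsilon\omega$. It vanishes on $x_n=a$. The boundary Lipschitz estimate, in parabolic cylinders of radius comparable to $R$, gives the upper bound for $u^+$.

For the lower bound, apply the same argument to $\alpha(x_n-b)-u^+$ in $\{x_n>b\}$. The bounds for $u^-$ are symmetric.

**Step 3. The interface becomes thinner.**

*Claim. There is a universal $c_*>0$ with the following property. Given $R,\vartheta>0$, there is $R'>0$ such that eventually, for all centers: if the interface lies between $a$ and $b$ in $\mathcal B_R$ and $b-a\ge\vartheta\varepsilon$, then in $\mathcal B_{R'}$ it lies in a sub-slab of width $(1-c_*)(b-a)$.*

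Let $\ell>0$ be a small universal constant, chosen below. Translate so that $x_0'=0$ and $a=0$. Rescale by a small fixed $r=r(R,\vartheta,\ell)$, and put $\theta=(b-a)/r$.

We keep the same notation after rescaling. Since $\theta\ge\vartheta\varepsilon/r$, we can choose $r$ so that (3.3) holds in $B_2\times\{|\tau-\tau_0|\le1\}$ with $a=0$, $b=\theta$, and $\ell\theta$ in place of $C_R\varepsilon$. We also have $\theta\to0$ and, eventually,
$$
\omega\le\ell\theta,\qquad|\alpha'|+|\beta'|\le\ell\theta\omega.
$$

*Gain in the slopes.* Consider
$$
\Phi_0=(\alpha+\ell\theta\omega)x_n-u^+\ \text{ in }\{x_n>0\},\qquad
\Phi_1=u^+-(\alpha-\ell\theta\omega)(x_n-\theta)\ \text{ in }\{x_n>\theta\}.
$$
Both are nonnegative and satisfy $L_+\Phi_i\le C\ell\theta\omega$. For $x_n>\theta$ they satisfy $|L_+\Phi_i|\le C\ell\theta\omega$ and $\Phi_0+\Phi_1\ge\alpha\theta$.

Suppose that $\Phi_0(e_n,s)\ge\alpha(s)\theta/2$. Then the Harnack inequality and the Hopf barrier give, with a universal $c_0>0$,
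$$
\Phi_0\ge(c_0\alpha\theta-C\ell\theta\omega)\,x_n\quad\text{in }(B_1\cap\{x_n>0\})\times[s+1,s+2].
$$
Otherwise the same bound holds for $\Phi_1$, with $x_n-\theta$ in place of $x_n$.

Let $p(t)$ be the measure of the set of $s\in[t-2,t-1]$ for which the first alternative holds. Then $0\le p\le1$ and $|p'|\le1$. The same argument in the solid gives a function $q$ with the same properties. In $B_1$ we obtain
$$
u^+\le\big(\alpha(1-c_0p\theta)+C\ell\theta\omega\big)x_n^+,\qquad
u^-\ge\big(\beta(1+c_0q\theta)-C\ell\theta\omega\big)x_n^-,\tag{3.4}
$$
and
$$
\begin{aligned}
u^+&\ge\big(\alpha(1+c_0(1-p)\theta)-C\ell\theta\omega\big)(x_n-\theta)^+,\\
u^-&\le\big(\beta(1-c_0(1-q)\theta)+C\ell\theta\omega\big)(x_n-\theta)^-.
\end{aligned}\tag{3.5}
$$

*A barrier.* Work on the window $|\tau-\tau_0|\le\ell^3$, and let $t_1$ be its initial time. We choose universal constants in the following order: $K$ large, then $K_1$ large, then $\ell$ small. Set
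$$
A_+=\alpha(1-c_0p\theta)+K_1\ell\theta\omega,\qquad A_-=\beta(1+c_0q\theta)-K_1\ell\theta\omega,
$$
$$
\kappa(t)=\theta\int_{t_1}^t\big[c_0(p\alpha+q\beta)-3K_1\ell\omega\big],\qquad d=x_n-\kappa(t)+\theta|x'|^2 .
$$
Then $|\kappa|\le C\theta\ell^3\le\theta\ell^2$, and $|d|\le4\ell$ in $B_{3\ell}$. In $B_{3\ell}$ define $\bar\chi=\mathbf 1_{\{d>0\}}$ and $\bar u=\bar u^+-\bar u^-$, where
$$
\bar u^+=A_+d^+-K\theta\omega(d^+)^2,\qquad\bar u^-=\big(A_-d^-+K\theta\omega(d^-)^2\big)^+ .
$$
We have $\bar u^+\ge0$ because $K_1\ge4K$. The coefficient $A_-$ is allowed to be negative.

We check that this is a supersolution. We have
$$
|\Delta d|+|D_td|\le C\theta,\qquad|A_\pm|\le C\omega,\qquad|A_\pm'|\le C\theta\omega,\qquad|\nabla d|\ge1.
$$
Hence, for either choice of sign,
$$
L_\pm\big(A_\pm d-K\theta\omega d^2\big)\le C\theta\omega-2K\theta\omega\le0 .
$$
The positive part of a subsolution is a subsolution. Therefore, as distributions,
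$$
L_+\bar u^+\le A_+|\nabla d|^2\delta(d),\qquad L_-\bar u^-\ge(A_-)^+|\nabla d|^2\delta(d).
$$
Since $D_t\bar\chi=(v-\kappa')\delta(d)$, it follows that eventually
$$
D_t\bar h-\Delta\bar u\ge\big[v-\kappa'-(A_+-A_-)|\nabla d|^2\big]\delta(d)\ge\big(K_1\ell\theta\omega-C\theta^2\omega\big)\delta(d)\ge0 .
$$

Next we check the ordering on the boundary. For $\ell\le|x|\le3\ell$, and in all of $B_{3\ell}$ at time $t_1$, we have
$$
d\ge x_n-\theta x_n^2\ge x_n-3\ell\theta|x_n|.
$$
At these points, (3.4) and the choice of $K_1$ give
$$
\bar u^+\ge(A_+-4K\ell\theta\omega)(1-3\ell\theta)x_n^+\ge u^+,\qquad
\bar u^-\le(A_-+4K\ell\theta\omega)^+(1+3\ell\theta)x_n^-\le u^- .
$$
Also $\chi\le\bar\chi$ at time $t_1$.

During the window the frame moves by at most $C\ell^3$. So (C) applies in a ball of radius $2\ell$ that is fixed in the original frame. We conclude that
$$
\chi=0\quad\text{in }B_\ell\cap\{x_n<\kappa(t)-\theta|x'|^2\}.
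$$
The symmetric argument, based on (3.5), gives $\chi=1$ in $B_\ell\cap\{x_n>\theta-\tilde\kappa(t)+\theta|x'|^2\}$. Here $\tilde\kappa$ is defined like $\kappa$, with $1-p$ and $1-q$ in place of $p$ and $q$.

By (P3) and $\int\psi\,d\tau\to0$, at $\tau=\tau_0$ we have
$$
\kappa+\tilde\kappa=\theta\int\big[c_0(\alpha+\beta)-6K_1\ell\omega\big]dt=\theta\ell^3\big(c_0-6K_1\ell+o(1)\big)\ge\tfrac12c_0\ell^3\theta .
$$
Both $\kappa$ and $\tilde\kappa$ are $C\theta$-Lipschitz in $\tau$. The claim follows, with $c_*=c_0\ell^3/4$.

For each $\vartheta$, finitely many applications of the claim give an $R(\vartheta)$ such that eventually the interface lies in a slab of width $\vartheta\varepsilon$ in every box $\mathcal B_{R(\vartheta)}$. By the Arzelà–Ascoli argument, there are a subsequence and a continuous function $g$, with $|g|\le C$, such that
$$
\text{the interface lies between }\varepsilon g(x',\tau)\pm o(\varepsilon)\quad\text{for }|x'|\le2,\ |\tau|\le\tfrac12.\tag{3.6}
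$$

**Step 4. The limit equation.** The functions $Y=(P-u)/(\varepsilon\omega)$ are uniformly bounded. Since $D_t\mathbf 1_{\{x_n>0\}}=\Delta P$, in the variables $(x,\tau)$ we have
$$
\Delta Y=\Big(\partial_\tau+\frac v\omega\partial_n\Big)\frac{\mathbf 1_{\{x_n>0\}}-h}{\varepsilon}.
$$
By (3.6) and $|u|\le C\varepsilon^2$, the last quotient converges to the measure $g\,\delta(x_n)$, uniformly in $\tau$.

Let $U$ be a weak-$*$ limit of $Y(x',x_n,\tau)+Y(x',-x_n,\tau)$. For test functions that are even in $x_n$, the drift term tends to zero: $v/\omega$ is bounded, and the normal derivative of the test function vanishes on the plane. Hence
$$
\Delta U=2g_\tau\,\delta(x_n).
$$
By (3.3), (3.6) and the $L^1(d\tau)$ convergence $(\alpha+\beta)/\omega\to1$,
$$
|U-g|\le C\,m_g(R)+C_R|x_n|\qquad\text{for }|x_n|<R/2,
$$
where $m_g$ is the modulus of continuity of $g$. Thus $|U|\le C$ and
$$
\Delta U=0\ \text{ for }x_n>0,\qquad U=g,\quad\partial_nU=g_\tau\ \text{ on }x_n=0.\tag{3.7}
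$$

To estimate $g$, mollify in $(x',\tau)$, which makes $U$ smooth up to the plane. Multiply (3.7) by $\zeta^2U$, where $\zeta(x,\tau)$ is a cutoff. The boundary term containing $\zeta_\tau$ is absorbed using
$$
\int_{x_n=0}\zeta g^2\le\int_{x_n>0}\big(|\nabla\zeta|U^2+2\zeta|U||\nabla U|\big).
$$
We get
$$
\sup_\tau\int_{x_n=0}\zeta^2g^2+\iint\zeta^2|\nabla U|^2\le C_\zeta\iint_{\operatorname{supp}\zeta}U^2 .
$$
Tangential derivatives of $U$ also solve (3.7). By induction, all $x'$-derivatives of $g$ are locally bounded, uniformly in $\tau$. Elliptic boundary estimates at each time then bound $\partial_\tau\nabla'g=\partial_n\nabla'U$. These bounds are universal and independent of the mollification. So $|\nabla'g(0,0)|\le C$, and near the origin
$$
|g(x',\tau)-g(0,\tau)-\nabla'g(0,0)\cdot x'|\le C\big(|x'|^2+|\tau||x'|\big).\tag{3.8}
$$

**Step 5. Conclusion.** Return to the fixed frame. Let $e'$ be the unit vector in the direction $(-\varepsilon\nabla'g(0,0),1)$. Fix $t$ with $|\tau(t)|\le\rho$, and put
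$$
y=\big(f(t)+\varepsilon g(0,\tau(t))\big)e_n,\qquad z=(x-y)\cdot e'.
$$
Eventually $|y|\le4\rho$. For fixed $s\in[\rho,\rho^{1/3}]$, (3.6) and (3.8) show that in $(y,t)+Q_s$ the interface eventually lies in $\{|z|\le C\varepsilon s^2\}$. This holds uniformly in $t$.

We apply Lemma 3.1 to $u^+$ twice, with center $(y,t)$ and direction $e'$.

1. Take $(s,r)=(\rho^{1/3},\rho^{2/3})$, $a=\alpha(t)$ and $E=C\varepsilon\omega(t)$. The new error is $C\rho^{2/3}\varepsilon\omega(t)$.
2. Take $(s,r)=(\rho^{2/3},14\rho)$, with the slope and error just obtained. The new error is $C\rho^{4/3}\varepsilon\omega(t)$.

Do the same for $u^-$. We find $\hat\alpha,\hat\beta\ge0$, within $C\rho^{-1/3}\varepsilon\omega$ of $\alpha,\beta$, such that at time $t$
$$
|u-\hat\alpha z^++\hat\beta z^-|\le C\rho^{4/3}\varepsilon\omega\quad\text{in }B_{10\rho}.
$$
In this ball the interface lies in $\{|z|\le C\rho^2\varepsilon\}$.

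Choose $\rho$ so small that $C\rho^{1/3}\le\frac12$ and $\rho\le\frac14$. After rescaling, (P1)–(P3) hold with the asserted parameters, and the new clock is at most $\rho\varepsilon^2\le(\varepsilon/2)^2$. ∎

## 4. Proof of Theorem 3

Let $I=[t_-,t_+]$, $M=1+\mu(B_4\times I)$ and $r=\sqrt\varepsilon$. By (2.2), $\mu(B_1\times J)\le C\varepsilon$ whenever $|J|\le5$. So we may assume $|I|>5$, and it suffices to consider times in $I'=[t_-+3,t_+-1]$. Testing the equation as for (3.2) gives
$$
|f(t)-f(s)|\le C\varepsilon\qquad\text{for }|t-s|\le1.\tag{4.1}
$$

**Step 1. Construction of a clock.** The function $w_I^+$ vanishes for $x_n<-2$, and $w_I^-$ vanishes for $x_n>2$. By Lemma 2.1, $\int_I\int_{B_3}|u|\le CM$. Define
$$
\omega_0(t)=\int_Ie^{-|t-s|}\int_{B_3}|u(x,s)|\,dx\,ds .
$$
Then $0<\omega_0\le C\varepsilon$, $|\omega_0'|\le\omega_0$ and $\int_I\omega_0\le CM$. Since $u^\pm$ are subcaloric, $|u|\le C\omega_0$ in $B_{5/2}\times[t_-+1,t_+]$.

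Fix $y'\in\mathbb R^{n-1}$ with $|y'|\le1$. Apply Lemma 3.1 to $u^\pm$ at the point $(y',f(t))$ and time $t$, with $s=1$, $a=0$, $\sigma=C\varepsilon$ and radius $30r$. We obtain $0\le\alpha,\beta\le C\omega_0$ such that, with $z=x_n-f(t)$,
$$
|u-\alpha z^++\beta z^-|\le Cr^2\omega_0\quad\text{in }B_{20r}\big((y',f(t))\big).\tag{4.2}
$$

By (4.1), the slopes found at time $t$ also work at all times in $[t-r^2,t]$. So slopes at times $r^2$ apart differ by at most $Cr\omega_0$. Interpolating linearly between the times in $r^2\mathbb Z$, we may assume that (4.2) holds on $I'$ with $|\alpha'|+|\beta'|\le C\omega_0/r$. Put
$$
\omega=\alpha+\beta+\sqrt r\,\omega_0,\qquad\psi=\sqrt r\,\omega_0/\omega\le1 .
$$
For small $\varepsilon$ we have
$$
|\omega'|\le r^{-2}\omega,\qquad\int_{I'}\psi\omega\,dt\le C\sqrt r\,M.\tag{4.3}
$$

Call $t_0\in I'$ *good* if $\int\omega>r$ over each of the two components of $I'\setminus\{t_0\}$, and
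$$
\sup_{t_0\in J\subset I'}\frac{\int_J\psi\omega}{\int_J\omega}<\frac{\varepsilon_0}4 ,
$$
where $J$ ranges over intervals. This supremum is continuous in $t_0$, so the set of good times is open.

**Step 2. Good times are regular.** Let $t_0$ be good, and let $x_0\in B_2$ be an interface point at time $t_0$ with $|x_0'-y'|<2r$. Center at $(x_0,t_0)$ and rescale by $r$.

By (4.3), $\omega$ becomes a clock. By (4.2), the solution becomes $(\varepsilon_1,\psi)$-planar with $\varepsilon_1=C\sqrt r$. To see that $|f|\le4$ after rescaling, note that (3.2) gives $|f|\le3+C\varepsilon_1$ for as long as $|f|\le4$, and that by (4.1) the jumps of $f$ are at most $Cr$.

Because $t_0$ is good, Proposition 3.2 can be iterated indefinitely. At step $j$ the flatness is $2^{-j}\varepsilon_1$, and $\psi$ has increased by at most $2C_0\varepsilon_1$. Its integral over the current time interval is at most $\varepsilon_0/2+4C_0\varepsilon_1\le\varepsilon_0$.

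The directions converge to a unit vector $e$ with $|e-e_n|\le C\varepsilon_1$. Define $\gamma$ by $\rho^\gamma=\frac12$. At time $t_0$, in $B_{10r}(x_0)$, we have $\chi=1$ above and $\chi=0$ below the set
$$
\big\{|(x-x_0)\cdot e|\le C\varepsilon_1r^{-\gamma}|x-x_0|^{1+\gamma}\big\}.
$$

Each vertical line contains an interface point, and by this estimate exactly one. So at good times the interface over $|x'-y'|<2r$ is a graph $x_n=F(x',t)$, uniformly $C^{1,\gamma}$ in $x'$. Planarity at step $j$ also gives
$$
|F(x_0',t)-F(x_0',t_0)|\le Cr\rho^j\qquad\text{for good }t\text{ with }\Big|\int_{t_0}^t\omega\Big|\le r\rho^j .
$$
Hence $F$ is locally Lipschitz in $t$.

On each side of the graph $u$ is caloric, and it has a strict sign by the strong maximum principle. The Hopf lemma holds in domains of this regularity, so locally $|u|\ge c|x_n-F|$. By (R), all these points are regular.

**Step 3. The other times carry little flux.** For $A\subset I'$ let
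$$
\nu(A)=\mu\big((B_2\cap\{|x'-y'|<r\})\times A\big).
$$
For intervals $J\subset I'$ with $|J|\ge r^2$ we have
$$
\nu(J)\le Cr^{n-1}\int_J\omega.\tag{4.4}
$$
To see this, split $J$ into pieces of length between $r^2$ and $2r^2$. On each piece, test (2.2) with a cutoff at scale $r$ around $(y',f(t))$, and use $|u|\le Cr\omega$ there.

The times that fail the first condition for goodness have $\nu$-measure at most $Cr^n$, by (4.4).

A time that fails the second condition lies in an interval $J$ with $\int_J\omega\le C\int_J\psi\omega$. Both $\omega$ and $\omega_0$ vary by bounded factors on intervals of length $r^2$, so we may assume $|J|\ge r^2$. Choose a subcover of such intervals with overlap at most two. By (4.3) and (4.4), these times have $\nu$-measure at most $Cr^{n-1}\sqrt r\,M$.

Finally, cover $B_1$ by $Cr^{1-n}$ columns $\{|x'-y'|<r\}$ and add the estimates. Since $\sqrt r=\varepsilon^{1/4}$, the theorem follows. ∎

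## 5. Almost every change of phase is regular

**Proposition 5.1.** *For any weak solution and a.e. $x$, the following holds. If $u(x,t)=0$ and $u(x,s)\ne0$ for some $s<t$, then $(x,t)$ is regular.*

*Proof.* Fix $J=[t_1,t_2]$. Let $S$ be the set of $x$ such that $u(x,t_1)<0<u(x,t_2)$ and $u(x,\cdot)$ has exactly one zero $\Theta(x)$ in $J$. The first zero is lower semicontinuous in $x$ and the last zero is upper semicontinuous. So $S$ is Borel and $\Theta$ is continuous on $S$.

By Lemma 2.4, countability and symmetry, it suffices to show that
$$
S'=\{x\in S:(x,\Theta(x))\in\Sigma\}
$$
is null. Suppose that it is not.

On $S\times J$ the measure $\mu^+$ is carried by the graph of $\Theta$. Also $\pi_J^+\ge dx$ on $S$, by (2.1). In particular the level sets of $\Theta$ are null.

Choose a density point $x_0\in S'$ that is also a Lebesgue point of $\pi_J^\pm$:
$$
|\pi_J^\pm-a^\pm dx|(B_r(x_0))=o(r^n),\qquad1\le a^+<\infty,\quad a^-<\infty .
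$$
Translate $(x_0,\Theta(x_0))$ to the origin, and rescale by a sequence $r_k\to0$. A subscript $k$ marks the rescaled objects.

**Step 1. The blow-up solves the obstacle problem.** For $\lambda\in(0,1)$ choose $t_k^\lambda$ so that
$$
|\{x\in S_k\cap B_1:\Theta_k(x)<t_k^\lambda\}|=\lambda|S_k\cap B_1|.
$$
By continuity of $\Theta$, $r_k^2t_k^\lambda\to0$ uniformly in $\lambda$. So $u_k\to0$ on bounded spatial sets, uniformly over all times between any two of the $t_k^\lambda$.

Let $w_k^\lambda$ be the integral of $u_k^+$ from the initial time of $J_k$ to $t_k^\lambda$. On $S_k$ we have $w_k^\lambda>0$ exactly when $\Theta_k<t^\lambda_k$. By (2.2) and the choice of $x_0$,
$$
\Delta w_k^\lambda=a^+\mathbf 1_{\{w_k^\lambda>0\}}+o(1)
$$
in total variation on each ball. For large $k$, $w_k^\lambda$ is also subharmonic on that ball.

By Lemma 2.1 these functions are locally bounded. Along a subsequence, $w_k^\lambda\to w^\lambda$ in $L^1_{\rm loc}$ and a.e., for every rational $\lambda$.

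The limit satisfies $0\le\Delta w^\lambda\le a^+$. Almost everywhere convergence gives $\Delta w^\lambda=a^+$ on $\{w^\lambda>0\}$. Since $w^\lambda\in W^{2,p}_{\rm loc}$, we have $\Delta w^\lambda=0$ a.e. on $K^\lambda:=\{w^\lambda=0\}$. Thus $w^\lambda$ solves the obstacle problem in $\mathbb R^n$, and
$$
\mathbf 1_{\{w_k^\lambda=0\}}\to\mathbf 1_{K^\lambda}\quad\text{in }L^1_{\rm loc}.\tag{5.1}
$$

The sets $K^\lambda$ decrease in $\lambda$, and $|K^\lambda\cap B_1|=(1-\lambda)|B_1|$. By (O) they are convex with $C^1$ boundary. The sets $K^\lambda\cap\overline B_1$ are nested convex bodies with continuous volume. So they depend continuously on $\lambda$ in the Hausdorff distance, uniformly on compact subsets of $(0,1)$.

**Step 2. A flat moving piece.** Choose $y\in B_1\cap K^{1/3}\setminus K^{2/3}$, and let $\lambda_*=\sup\{\lambda:y\in K^\lambda\}$. Pass to a further subsequence so that Step 1 also holds for $\lambda_*$. Then $y\in\partial K^{\lambda_*}$, and $y\notin K^\lambda$ for $\lambda>\lambda_*$.

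Move $y$ to the origin, and rotate so that $e_n$ is the outer normal of $K^{\lambda_*}$ there. For $\lambda$ near $\lambda_*$ we have $K^\lambda=\{x_n\le G_\lambda(x')\}$ near the origin. The functions $G_\lambda$ are concave and converge uniformly to $G_{\lambda_*}$ as $\lambda\to\lambda_*$, and $\nabla G_{\lambda_*}(0)=0$.

Fix a small $\varepsilon>0$. By concavity, $G_\lambda$ is $\varepsilon$-Lipschitz in a fixed neighborhood of $0$ for all $\lambda$ near $\lambda_*$. Moreover $G_\lambda(0)$ is continuous in $\lambda$, and is negative for $\lambda>\lambda_*$.

We can therefore find a small $s>0$ and rationals $\lambda_*<\lambda_0<\dots<\lambda_m$ such that each $G_{\lambda_j}$ is $\varepsilon$-Lipschitz on $|x'|\le5s$, and the heights $g_j=G_{\lambda_j}(0)$ satisfy
$$
g_0\ge-\varepsilon s,\qquad0<g_{j-1}-g_j\le\varepsilon s,\qquad g_m=-s .
$$

**Step 3. The solutions $u_k$ are flat.** Fix $1\le j\le m-1$.

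On compact subsets of the interior of $K^{\lambda_{j+1}}$, the subharmonic functions $w_k^{\lambda_{j+1}}$ tend to zero uniformly. By Lemma 2.2, $u_k<0$ on any such compact set up to time $t_k^{\lambda_{j+1}}$, for large $k$.

On the other side we apply Lemma 2.3, with
$$
D=\{|x'|<5s,\ G_{\lambda_{j-1}}(x')<x_n<5s\},\qquad J_k^1=[t_k^{\lambda_{j-1}},t_k^{\lambda_j}],\qquad J_k^2=[t_k^{\lambda_j},t_k^{\lambda_{j+1}}].
$$
Its three hypotheses hold for the following reasons.

- The integral of $u_k^+$ over $J_k^1\cup J_k^2$ is bounded by Step 1.
- The integral of $u_k^-$ vanishes on $S_k\cap\{w_k^{\lambda_{j-1}}>0\}$, and by (5.1) this set fills $D$ up to measure $o(1)$. The integral is bounded by Lemma 2.1, so it tends to zero in $L^1(D)$.
- The limit $W=w^{\lambda_j}-w^{\lambda_{j-1}}$ is nonnegative and harmonic in the connected set $D$. It is positive near $(0,g_{j-1})$, and hence in all of $D$.

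So, for large $k$ and $t\in[t_k^{\lambda_j},t_k^{\lambda_{j+1}}]$, in $B_{4s}$ we have
$$
u_k>0\ \text{ for }x_n>g_j+6\varepsilon s,\qquad u_k<0\ \text{ for }x_n<g_j-6\varepsilon s .
$$

**Step 4. Contradiction.** Let $I_k=[t_k^{\lambda_1},t_k^{\lambda_m}]$. Theorem 3, applied at scale $s$, gives
$$
\limsup_k\mu_k\big(\Sigma_k\cap(B_s\times I_k)\big)\le C\varepsilon^{1/4}(1+a^++a^-)s^n .
$$
On the other hand, the measure on the left is at least $|\{x\in S_k'\cap B_s:\Theta_k(x)\in I_k\}|$. By the choice of $x_0$ and (5.1), this tends to
$$
|B_s\cap K^{\lambda_1}\setminus K^{\lambda_m}|\ge c(n)s^n .
$$
For small $\varepsilon$ the two bounds are incompatible. ∎

## 6. The stationary part of the free boundary

A front at rest can carry heat flux while having null spatial projection. Proposition 5.1 does not see such fronts. The next result treats them.

**Proposition 6.1.** *For any weak solution, a compact set $E\subset\Sigma$ with null spatial projection satisfies $\mu(E)=0$.*

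*Proof.* Suppose that $m=\mu(E)>0$. Let $E_\delta$ be the $\delta$-neighborhood of $E$. As $\delta\to0$, both $\mu(E_\delta\setminus E)$ and $\sup_{E_\delta}|u|$ tend to zero.

**Step 1. Choice of cylinders.** Fix a small $\delta$. Cut the time range of $E$ into finitely many pieces of length at most $\delta/2$. Tile space by half-open cubes $q$ of diameter $r\ll\delta$, with centers $x_q$.

For each cube, cut each time piece into consecutive intervals $J$ with $\mu(E\cap(q\times J))=r^n$, and one remainder of smaller mass. The projection of $E$ is compact and null, so only $o(r^{-n})$ cubes meet it. Hence the remainders have total mass $o(1)$ as $r\to0$. For small $r$ there are therefore at least $m/(2r^n)$ boxes $q\times J$.

The cylinders $B_{4r}(x_q)\times J$ lie in $E_\delta$ and have bounded overlap. By Chebyshev's inequality, one of them satisfies
$$
\mu(B_{4r}(x_q)\times J)\le Cr^n,\qquad\mu\big((B_{4r}(x_q)\times J)\setminus E\big)\le Cr^n\mu(E_\delta\setminus E)/m .
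$$

Recall that $|\partial_t\chi|\le\mu$ and $|\partial_t\chi|(E)=0$. Rescale these cylinders and let $\delta\to0$. We obtain solutions $u_k$ in $B_4\times J_k$ with $\sup|u_k|\to0$ and
$$
\mu_k(B_1\times J_k)\ge1,\qquad\mu_k(B_4\times J_k)\le C,\tag{6.1}
$$
$$
\mu_k\big((B_4\times J_k)\setminus\Sigma_k\big)\to0,\qquad|\partial_t\chi_k|(B_4\times J_k)\to0.\tag{6.2}
$$
Split $J_k$ into consecutive intervals $J_k^1,J_k^2$ with $\mu_k(B_1\times J_k^i)\ge\frac12$.

**Step 2. The blow-up is harmonic.** Write $w_k^\pm=\int_{J_k}u_k^\pm$. By (2.3) and (6.2), the set where both functions are positive has measure $o(1)$. So along a subsequence one of them, say $w_k^-$, vanishes on a third of $B_3$. By Lemma 2.1 it is bounded in $B_3$.

The set $\{w_k^->0\}\cap B_3$ has measure bounded below. Otherwise $w_k^-\to0$ in $L^1(B_3)$ along a subsequence, and (2.2) gives $\mu_k^-(B_1\times J_k)\to0$. Since $\mu_k^+-\mu_k^-=\partial_t\chi_k$, this contradicts (6.1) and (6.2). Hence Lemma 2.1 also bounds $w_k^+$ in $B_3$.

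Along a subsequence, $\int_{J_k^i}u_k^\pm$ converges in $L^1(B_3)$ to some $W_i^\pm\ge0$, and
$$
(W_1^++W_2^+)(W_1^-+W_2^-)=0\quad\text{a.e.}\tag{6.3}
$$
By (2.1) and (6.2), $W_i=W_i^+-W_i^-$ is harmonic. By (2.2), the measures $\mu_k(\,\cdot\times J_k^i)$ converge weakly to $\Delta|W_i|$, which is therefore nonzero. So each $W_i$ changes sign. By (6.3), analyticity and the strong maximum principle, $W_1$ and $W_2$ have the same positivity set and the same negativity set.

Apply Lemma 2.3 in each of these two sets, exchanging the phases for the second. On any compact subset of $\{W_2\neq0\}$, for large $k$, the function $u_k(\cdot,t)$ has the sign of $W_2$ for all $t\in J_k^2$.

**Step 3. Contradiction.** By the Hopf lemma there is $y\in B_3$ with $W_2(y)=0$ and $\nabla W_2(y)\ne0$. Given $\varepsilon>0$, for small $s$ the nodal set in $B_{4s}(y)$ lies within $\varepsilon s/2$ of its tangent plane. So for large $k$, Theorem 3 applies to $u_k$ at scale $s$ on $J_k^2$, with $f=0$.

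Let $k\to\infty$ and use (6.2). We get
$$
(\Delta|W_2|)(B_s(y))\le C\varepsilon^{1/4}\Big(s^n+(\Delta|W_2|)\big(\overline B_{4s}(y)\big)\Big).
$$
Near $y$, the measure $\Delta|W_2|$ is $2|\nabla W_2|$ times surface measure on the nodal set. Dividing by $s^{n-1}$ and letting $s\to0$ gives $1\le C\varepsilon^{1/4}$. This is false for small $\varepsilon$. ∎

**Proof of Theorem 1.** By (H) and Proposition 5.1, the spatial projection of $\Sigma$ is null. The projection of $\Sigma\cap(\Omega\times[t_1,t_2])$ is also relatively closed. This proves (c).

Proposition 6.1 and inner regularity give (a). The statement without (H) follows in the same way.

For (b), it now suffices to show that $\operatorname{supp}\mu=\Gamma$. Suppose that $\mu=0$ in a cylinder around $(x_0,t_0)\in\Gamma$. Then $u^\pm$ are nonnegative caloric functions there, vanishing at $(x_0,t_0)$. By the strong maximum principle, $u\equiv0$ in the part of the cylinder where $t\le t_0$. This contradicts (H) and Lemma 2.4. ∎

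## 7. Proof of Proposition 2

By Vitali's theorem, almost all of $\mathbb R^n\setminus N$ is covered by disjoint closed balls $\overline B_{r_i}(x_i)$, where $r_i\le1$ and $r_i$ is at most the distance from the ball to $N$. Cut each ball into the central ball $A_{i,0}=B_{r_i/2}(x_i)$ and the shells
$$
A_{i,j}=\{1-2^{-j}<|x-x_i|/r_i<1-2^{-j-1}\},\qquad j\ge1 .
$$
Choose a continuous $u_0$ that has sign $(-1)^j$ in $A_{i,j}$, vanishes elsewhere, and satisfies $|u_0|\le\eta$. Let $u$ be the bounded weak solution with this initial temperature, and let $h_0$ be its initial enthalpy. Since $|\{u_0=0\}|=0$, (H) holds.

For a liquid piece $A=A_{i,j}$, consider the one-phase solution with initial enthalpy $h_0\mathbf 1_A$. It is radial, and its liquid region is a shell or a ball containing $A$. By conservation of enthalpy, this region has volume at most $(1+\eta)|A|$. If $\eta=\eta(n)$ is small, it never enters more than a quarter of the radial width of a neighboring piece.

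These one-phase solutions therefore have disjoint supports, so their sum is a solution. By (C), its enthalpy dominates $h$. Hence $\chi=0$ for all time on the middle half of each solid piece. By symmetry, $\chi=1$ on the middle half of each liquid piece.

Every neighborhood of a point $x\in N$ contains one of the balls. So for every $t>0$ we have $u(x,t)=0$, and $\chi(\cdot,t)$ is not monotone in any direction near $x$. Near a regular point it would be monotone in the normal direction. Thus $(x,t)\in\Sigma$. ∎
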